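\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\J}{\mathcal J}
\newcommand{\M}{\mathcal M}
\newcommand{\Sp}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Acc}{Acc}

\begin{document}
\title{Density of hyperbolicity in the Speiser class}
\author{Claude}
\date{Autonomous unpublished manuscript}
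\maketitle

\begin{abstract}
We prove that a transcendental entire function with finitely many singular values carries no invariant line field on its Julia set. As a consequence, hyperbolic maps are dense in the Eremenko--Lyubich parameter space of every such function. Nothing is assumed about the singular orbits, the order of growth, the tracts or the multiplicities of the critical points.
\end{abstract}

\section{Introduction and main results}

The \emph{Speiser class} $\Sp$ consists of the transcendental entire functions with only finitely many critical and asymptotic values. A function $f\in\Sp$ is \emph{hyperbolic} if each of these singular values is attracted by an attracting cycle. Eremenko and Lyubich \cite{EL92} attached to $f$ the parameter space $\M_f$ of all entire functions $\varphi\circ f\circ\psi^{-1}$, where $\varphi$ and $\psi$ are quasiconformal homeomorphisms of $\C$. It is a complex manifold of dimension $q+2$, where $q$ is the number of singular values. They proved that stable maps are dense in $\M_f$. The \emph{hyperbolicity conjecture} for the Speiser class asserts that hyperbolic maps are dense as well; see \cite{EL92,RvS11,AC1}.

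Earlier results in this direction restrict the singular orbits. Aspenberg and Cui \cite{AC1} showed that Speiser functions satisfying a Misiurewicz condition are limits of hyperbolic maps. For exponential maps there are related results under Misiurewicz, non-recurrence and Collet--Eckmann conditions \cite{Do,AC2,UZ}. Rempe and van Strien \cite{RvS15} proved density of hyperbolicity in classes of real functions with real singular values. Our first result is the conjecture itself.

\begin{theorem}\label{dense}
For every $f\in\Sp$, hyperbolic maps are dense in $\M_f$.
\end{theorem}

An \emph{invariant line field} on the Julia set $\J(f)$ is a measurable function $\mu$ such that $|\mu|=1$ on a set $E\subset\J(f)$ of positive area, $\mu=0$ elsewhere, and $f^*\mu:=(\mu\circ f)\,\overline{f'}/f'=\mu$ almost everywhere. Theorem \ref{dense} will be deduced from the following result, which was also conjectured; see \cite[Section 8.6]{BR}.

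\begin{theorem}\label{nolf}
No function $f\in\Sp$ has an invariant line field on its Julia set.
\end{theorem}

Some hypothesis on the singular values is needed, by an example of Eremenko and Lyubich \cite{EL87}. Line fields had been excluded on the escaping set by Rempe \cite{Re}, on the radial Julia set in \cite{RvS11,MR}, and for non-recurrent functions with bounded post-singular set in \cite{GKS,RvS11}. Theorem \ref{nolf} allows any finite number of recurrent and unbounded singular orbits. They may pass through infinitely many tracts and near critical points of unbounded multiplicity.

\begin{remark}
Hyperbolicity persists throughout a component of stability \cite[Corollary G]{ABF}. By Theorem \ref{dense}, the bifurcation locus of $\M_f$ is therefore exactly the set of non-hyperbolic maps. Meromorphic functions are not covered, since we use the maximum principle repeatedly.
\end{remark}

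The proof of Theorem \ref{nolf} starts, as in McMullen's book \cite{McM}, by magnifying the line field at a Lebesgue point. Usually one then needs geometric bounds which carry small scales to a large scale with bounded degree. We replace such bounds by two statements. The first is that no iterate can be close to the identity on a disk where the line field is nearly constant. The second, deduced from the first, is that suitably rescaled iterates converge to \emph{inner} functions. An inner function compatible with a constant line field is the quotient by one of four kinds of affine groups, and we exclude each of them.

Several ideas are borrowed. The use of approximate Fatou coordinates and successive return maps follows Yoccoz and Shishikura \cite{Yo,Sh}. The counting of hyperbolic area in Section \ref{sarea} was suggested by Ye's proof of the no wandering domains theorem \cite{Ye}. The quantity $E_r$ in Section \ref{sinner} is a truncated form of the entropy of an inner function (compare \cite{Iv}), and the function in Lemma \ref{psh} is of the kind used by Diederich and Ohsawa on disk bundles \cite{DO}. The passage from line fields to hyperbolicity is the dimension count of Ma\~n\'e, Sad and Sullivan and of McMullen and Sullivan \cite{MSS,McS}.

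\medskip
\noindent\emph{Structure of the article.} Section 2 contains background on parameter spaces and line fields. Iterates close to the identity are treated in Section 3. Theorem \ref{nolf} is proved in Section 4, which uses only Proposition \ref{noid} from Section 3. Theorem \ref{dense} is proved in Section 5.

\section{Some preliminaries}

\subsection{Speiser functions}

We use the following known results.

\begin{theorem}[Eremenko--Lyubich \cite{EL92}]\label{EL}
Let $f\in\Sp$ have $q$ singular values.
\begin{itemize}
\item[$(i)$] $\M_f$ is a complex manifold of dimension $q+2$. Locally its elements have the form $\varphi_\lambda\circ f\circ\psi_\lambda^{-1}$, with $\varphi_\lambda,\psi_\lambda$ holomorphic in $\lambda$. Quasiconformal deformations which depend holomorphically on a parameter define holomorphic maps into $\M_f$.
\item[$(ii)$] $f$ has no wandering domains, no Baker domains, and at most $q$ attracting cycles.
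\item[$(iii)$] Multipliers of cycles are nowhere locally constant on $\M_f$. On an open and dense subset of $\M_f$ there are no indifferent cycles, and the Julia set locally moves by a holomorphic motion which respects the dynamics.
\end{itemize}
\end{theorem}

\begin{theorem}[Rempe {\cite[Theorem 1.2]{Re}}]\label{escape}
A transcendental entire function with bounded singular set has no invariant line field on the set of points whose orbits tend to $\infty$.
\end{theorem}

\subsection{Line fields}

From now until the end of Section 4 we assume, for a contradiction, that $f\in\Sp$ has an invariant line field $\mu$, carried by $E\subset\J(f)$.

A disk is \emph{$\delta$-flat} if the mean of $|\mu-\mu_0|$ over it is at most $\delta$ for some constant $\mu_0$ with $|\mu_0|=1$. We use the same word for line fields on tori $\C/\Lambda$. A map $z\mapsto az+b$ with $a\in\R\setminus\{0\}$ and $b\in\C$ is called \emph{real-affine}.

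\begin{lemma}\label{affine}
Let $G_n$ be holomorphic maps which converge on a domain to a non-constant map $G$. Suppose that $G_n^*\mu_n=\mu_n$, where $\mu_n$ converges in $L^1_{\rm loc}(\C)$ to a constant of modulus one. Then $G$ is real-affine.
\end{lemma}

\begin{proof}
Away from the critical points of $G$ we can pass to the limit, which gives $\overline{G'}=G'$.
\end{proof}

The next lemma is known \cite{RvS11,MR}. We include the short argument with linearizing maps.

\begin{lemma}\label{nocont}
There is no non-empty open set on which $\mu$ agrees almost everywhere with a continuous function of modulus one.
\end{lemma}

\begin{proof}
Such a set lies in $\J(f)$ and so contains a repelling periodic point. Let $\Psi$ be its entire linearizing map, so that $\Psi(az)=f^p(\Psi(z))$. The line field $\Psi^*\mu$ is invariant under $z\mapsto az$ and continuous at $0$, hence constant. Thus all local solutions of $\Psi\circ\gamma=\Psi$ are real-affine. They form a discrete group $\Gamma$ of maps $z\mapsto\pm z+b$, whose orbits are the fibres of $\Psi$. The subgroup $a\Gamma a^{-1}$ has finite index in $\Gamma$. Hence the generic fibre of $f^p$ is finite, which is impossible.
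\end{proof}

Let $\Acc(x)$ be the set of finite accumulation points of the orbit of $x$.

\begin{lemma}\label{ergodic}
Outside a set of area zero, $\Acc(x)$ takes only finitely many values for $x\in E$.
\end{lemma}

\begin{proof}
Suppose that $E$ contains $q+3$ disjoint completely invariant sets $E_i$ of positive area. Integrating the Beltrami coefficients $\sum t_i\mu|_{E_i}$ gives normalized quasiconformal maps $h_t$, and a holomorphic map $t\mapsto h_t\circ f\circ h_t^{-1}$ from $\D^{q+3}$ to $\M_f$. Its fibre over $f$ contains a non-constant path starting at $0$. Along this path $h_t$ commutes with $f$. By continuity it fixes every periodic point, and so every point of $\J(f)$. Then $\bar\partial h_t=0$ almost everywhere on $\J(f)$, a contradiction. Hence $E$ has finitely many ergodic components. Finally, for each rational disk $B$ the set $\{x:\Acc(x)\cap B\neq\emptyset\}$ is completely invariant.
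\end{proof}

\noindent\textbf{\emph{Notations.}} We write $V$ for the set of singular values, $q=\#V$, and $P_n=\bigcup_{0\le j<n}f^j(V)$. Thus $P_n$ contains the singular values of $f^n$, and $\#P_n\le qn$. Euclidean disks are denoted by $D(a,r)$, and $\D=D(0,1)$. Hyperbolic metrics have curvature $-1$. For a finite set $Z$ we write $\rho_Z$ for the hyperbolic density of $\C\setminus Z$; its total area is less than $2\pi\#Z$. The letters $c,C$ denote positive constants which may change from line to line. Limits are taken along subsequences without further mention. We often use that if $f^n$ is univalent on a set, then so is $f^j$ for all $j\le n$.

\section{Iterates close to the identity}

The goal of this section is the following statement.

\begin{proposition}\label{noid}
There is $\eps_0>0$ such that for every $\eps_0$-flat disk $D(a,r)$ and every $p\ge1$,
$$\sup_{D(a,r)}|f^p-\id|\ge\eps_0r.$$
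\end{proposition}

An iterate close to the identity moves points along long parallel ribbons. We show that some ribbon returns, and that it returns with almost no sideways drift. Repeating this at smaller and smaller scales confines typical orbits to sets which are too thin.

\subsection{Charts}

Let $g=f^p$ and $Q_M=\{|\re z|<M,\ |\im z|<M\}$. A \emph{chart of size $M$} for $g$ is a holomorphic map $\Phi$ on $\{\re z>-M,\ |\im z|<M\}$ which is univalent on $Q_M$ and satisfies $\Phi(z+1)=g(\Phi(z))$. It is an \emph{$\eps$-chart} if $|\Phi'/\Phi'(0)-1|\le\eps$ on $Q_M$. By $\Phi^{-1}$ we mean the inverse of $\Phi|_{Q_M}$. We record four standard facts.

\smallskip
(C1) \emph{Let $g$ be univalent on $D(x,L|\tau|)$ and $|g-\id-\tau|\le\eta|\tau|$ there, with $L$ large and $\eta$ small. Then $g$ has a chart of size $L/4$ with $\Phi(0)=x$. Moreover $\Phi'/\tau\to1$ uniformly on $Q_{L/4}$ as $\eta\to0$ and $L\to\infty$.}

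Indeed, normalize $x=0$ and $\tau=1$. Linear interpolation between a vertical segment and its image is $(1+O(\eta))$-quasiconformal. Straighten it on $\C/\Z$ and extend by $g^{\pm1}$. Koebe's theorem then gives $\Phi'(z)=(1+O(1/L))(\Phi(z+1)-\Phi(z))$. Compare \cite{Sh}.

\smallskip
(C2) \emph{Let $F$ be univalent on $\{|\im z|<R\}$ and commute with $z\mapsto z+1$. On $\{|\im z|<R/2\}$, its $C^1$ distance from a translation tends to $0$ as $R\to\infty$.}

By Koebe's theorem, $F'$ is bounded at a definite distance from the boundary. It is periodic with mean $1$, so $F'-1$ decays exponentially towards the middle of the strip.

\smallskip
(C3) \emph{Let $w$ be a quasiconformal map between flat tori. Suppose that its Beltrami coefficient $\nu$ satisfies $|\nu|\le k<1$ and is close in the mean to a constant $\nu_0$. Let $A$ be the $\R$-linear map homotopic to $w$, scaled so that $\partial A=1$. Then $\bar\partial A$ is close to $\nu_0$, and $Dw$ is close to $A$ in the square mean. The bounds do not depend on the tori.}

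To see this, write $w=A+u$. Then $\bar\partial u+(\bar\partial A-\nu_0)=\nu\,\partial u+(\nu-\nu_0)$, and the functions $\partial u$ and $\bar\partial u$ have mean zero and equal $L^2$ norms.

\smallskip
(C4) \emph{Let $F$ be as in} (C2)\emph{, with $R$ large and $|\im F(0)|\ge1/2$. Near the closed band between $\R$ and $F(\R)$ there is a conformal map $\xi$ with
$$\xi(z+1)=\xi(z)+1,\qquad \xi\circ F=\xi+\omega,\qquad \im\omega\ne0,$$
and $\xi'$ is close to $1$ in the square mean over the band.}

For this, glue the band by $F$ and $z\mapsto z+1$, uniformize the resulting torus, and apply (C2) and (C3). In particular, a line field which is nearly constant on the band is nearly constant in the coordinate $\xi$.

\smallskip
Call a point $\zeta$ \emph{$n$-regular} (for $g$) if $\sigma=|g(\zeta)-\zeta|>0$ and if, on $D(\zeta,1000\sigma)$, the map $f^n$ is univalent and $|g'-1|\le1/100$.

\begin{lemma}[Cancellation]\label{cancel}
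Let $\zeta$ be $n$-regular and $\zeta'$ be $n'$-regular, with $n\ge n'$. If $f^n(\zeta)=f^{n'}(\zeta')$, then $f^{n-n'}(\zeta)=\zeta'$.
\end{lemma}

\begin{proof}
Let $N$ be the set of points $w$ such that $g$ is injective on $D(w,10|g(w)-w|)$ and $|g^2(w)-g(w)|/|g(w)-w|\in[1/2,2]$. Since $f$ commutes with $g$, Koebe's theorem shows that $N$ contains $f^i(\zeta)$ for $i\le n$ and $f^i(\zeta')$ for $i\le n'$. If $w,w'\in N$ and $f(w)=f(w')$, then $g(w)=g(w')$. Hence $|w-w'|\le5|g(w)-w|$, and so $w=w'$. Apply this $n'$ times.
\end{proof}

\subsection{Ribbons return}\label{sarea}

For an iterate $g=f^p$ put $X=g-\id$, and let $r(z)$ be the radius of the largest disk about $z$ on which $g$ is univalent. The function $r$ is $1$-Lipschitz. If $|g'(z)|\le2$, then $|X''|\le C/r(z)$ on $D(z,r(z)/2)$. The line field plays no role in this subsection, whose results hold for every Speiser function.

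\begin{lemma}\label{metric}
There are absolute constants $c,C$ with the following properties.
\begin{itemize}
\item[$(i)$] If $|X(z)|\le r(z)/4$ and $|X'(z)|\le1/4$, then $\#P_{2p}\geq2$ and $\rho_{P_{2p}}(z)\ge c/r(z)$.
\item[$(ii)$] Let $\eta>0$ be small. If $|X|\le\eta r$ on a connected set and $|X'|\le\sqrt\eta$ at one of its points, then $|X'|\le C\sqrt\eta$ on the whole set.
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ It suffices to find two points of $P_{2p}\cap D(z,Cr(z))$ at distance at least $r(z)/C$ from each other. Suppose that this fails for a sequence $g_n$, normalized so that $z=0$ and $r(0)=1$. Then the sets $P_{2p}$ accumulate in $\C$ at most at one point $v$.

Over annuli exhausting $\C\setminus\{v\}$ the maps $g_n$ are coverings. So the inverse of $g_n|_\D$ continues to a univalent function on a cyclic cover of such an annulus. Let the degrees of these covers tend to $d\le\infty$. The limit is a univalent function of $(w-v)^{1/d}\in\C\setminus\{0\}$, or of $\log(w-v)\in\C$, and hence a M\"obius map in this variable. Thus $g_n$ converges to $v+a(z-b)^{\pm d}$ away from $b$, or to $v+ae^{bz}$. The maximum principle excludes negative exponents and gives convergence on all of $\C$.

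Since $r(0)=1$, the limit $g_\infty$ is not affine. Therefore $v$ is a limit of points of $P_p$. As $g(P_p)\subset P_{2p}$, we get $g_\infty(v)=v$. Hence $g_\infty(z)=v+a(z-v)^d$ with $d\ge2$ and $|v|\ge1$. Now
$$|g_\infty'(0)|=d\,|g_\infty(0)-v|/|v|\ge3/2,$$
a contradiction.

$(ii)$ Otherwise $|X'(z)|=t:=C\sqrt\eta$ at some point $z$ of the set. On $D(z,ctr(z))$ we have $|X'-X'(z)|\le t/2$. If $C$ is large, then $|X|>\eta r$ on the boundary of this disk. So the disk contains the whole set, which is impossible.
\end{proof}

\begin{lemma}[Return lemma]\label{return}
Given $q$ and $R\ge10^4$, there are $H\geq 3R$ and $\eps>0$ with the following property. Let $\Phi$ be an $\eps$-chart of size $2H$ for $g=f^p$, and suppose that $\Phi^{-1}(\J(f))$ meets every unit disk in $Q_{2H}$. Put
$$W=\Phi(\{0\le\re z<1,\ |\im z|\le H\}).$$
Then there are $\zeta\in W$ and $m\ge1$ such that $f^m(\zeta)\in W$ and $f^m$ is univalent on $D(\zeta,R|\Phi'(0)|/2)$.
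\end{lemma}

\begin{proof}
We choose $\eta$ small in terms of $R$, then a large integer $K$. We put $H=3R(K+1)$ and finally take $\eps$ small. Consider
$$\delta(z)=\frac{|X(\Phi(z))|}{r(\Phi(z))},\qquad B(z)=\frac{\Phi'(z)\Phi'(z+1)}{(\Phi(z+1)-\Phi(z))^2}.$$
With $w=\Phi(z)$ and $w'=g(w)$ we have, whenever $\delta(z)$ is small,
\begin{equation}\label{cocycle}
\frac{B(z+1)}{B(z)}=\frac{g'(w)g'(w')(w'-w)^2}{(g(w')-g(w))^2}=1+O(\delta(z)^2).
\end{equation}
This follows from Koebe's theorem, since the middle expression is symmetric in $w,w'$ and equals $1$ on the diagonal.

For $1\le i\le K$ consider the ribbon $\{\re z\ge-R,\ |\im z-3Ri|\le R\}$. Let $t_i$ be the supremum of those $t$ for which $\delta<\eta$ and $|B-1|<\eta$ on its part with $\re z\le t$. The choice of $K$ and $\eps$ gives $t_i\ge3R$. Up to $t_i$ we have $|X'\circ\Phi|\le C\sqrt\eta$ by Lemma \ref{metric}, and hence $\Phi'=(1+O(\sqrt\eta))\,X\circ\Phi$. So on each piece of the ribbon of length $10R$, the derivative $\Phi'$ is nearly constant, $\Phi$ is univalent, and $\delta$ varies by a bounded factor.

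The iterates of $f$ cannot all be univalent near a point of the Julia set. Therefore $t_i<\infty$. At some point with $\re z=t_i$ we have $\delta=\eta$ or $|B-1|=\eta$. In both cases, using \eqref{cocycle} in the second,
$$\int_{T_i}\delta^2\,dA\ge c\eta^2,\qquad T_i=\{0\le\re z\le t_i-2R,\ |\im z-3Ri|<1\}.$$
By Lemma \ref{metric}, $\Phi^*\rho_{P_{2p}}\ge c\delta$ on $T_i$. For $j<p$ we also have $(f^j)^*\rho_{P_{3p}}\ge\rho_{P_{2p}}$, because $f^j$ is a covering over $\C\setminus P_{3p}$ and $f^{-j}(P_{3p})\supset P_{2p}$. Hence
$$\sum_{0\le j<p}\ \sum_{i=1}^K\int_{T_i}\big((f^j\circ\Phi)^*\rho_{P_{3p}}\big)^2dA\ge c\eta^2Kp.$$
For large $K$ this exceeds $6\pi qp$, which bounds the area of $\C\setminus P_{3p}$. So $f^j(\Phi(z))=f^{j'}(\Phi(z'))$ for two distinct pairs $(j,z)$ and $(j',z')$.

Write $z=a+k$ and $z'=b+k'$ with $\re a,\re b\in[0,1)$, and put $n=j+kp$ and $n'=j'+k'p$. We may assume that $n\ge n'$. The maps $f^n\circ\Phi$ and $f^{n'}\circ\Phi$ are univalent on $D(a,R-1)$ and $D(b,R-1)$. Lemma \ref{cancel} gives $f^{n-n'}(\Phi(a))=\Phi(b)$. Since the two pairs are distinct, $n\neq n'$.
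\end{proof}

\subsection{Returns do not drift}

Let $\alpha$ be a repelling point of period $d$, with multiplier $e^b$ and linearizing map $\Psi$. The line field $(\Psi\circ\exp)^*\mu$ descends to the torus $\C/\Lambda_\alpha$, where $\Lambda_\alpha=2\pi i\Z+b\Z$.

\begin{lemma}\label{torus}
There is $\delta_0\in(0,1)$, depending only on $q$, such that this line field is not $\delta_0$-flat if $\Lambda_\alpha$ contains a non-zero vector shorter than $2\pi$.
\end{lemma}

\begin{proof}
Take $H$ and $\eps$ from Lemma \ref{return} with $R=10^4$, and let $K$ be much larger than $H/\eps$. Suppose that the line field is $\delta_0$-flat, with $\delta_0$ very small. Give the vector $2\pi ik+lb$ the \emph{index} $ld$. A shortest vector of $\Lambda_\alpha$ has non-zero index $p$, and we may assume $p>0$. After dividing by this vector, the lattice is $\Z+\omega\Z$ with $\im\omega\ge1/2$.

Choose $t\in\D$ so that, on this torus, $t\mu$ is close in the mean to the Beltrami coefficient of $x+iy\mapsto x+4Kiy$. Replace $f$ by its quasiconformal deformation with coefficient $t\mu$, which again has $q$ singular values. By (C3) we now have $\im\omega\ge K$, and the Julia set occupies nearly all of the torus. In the normalized coordinate the linearizing map becomes $\Phi(z)=\Psi(e^{\gamma z})$, where $\re\gamma>0$ and $\Phi(z+1)=f^p(\Phi(z))$. The period $2\pi i/\gamma$ is a lattice vector of index zero. So it is not in $\Z$, and $|\gamma|\le2\pi/K$.

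By averaging, there is a translate of $Q_{2H}$ in which every unit disk meets the preimage of the Julia set. Move it far to the left by an integer. There $\Phi$ is an $\eps$-chart. Lemma \ref{return} gives $m\ge1$ and points $a,a'$ with
$$f^m(\Phi(a))=\Phi(a'),\qquad |\re(a'-a)|<1,\qquad|\im(a'-a)|\le2H.$$
The map $F=\Phi^{-1}\circ f^m\circ\Phi$ is defined on $D(a,10)$ by Koebe's theorem, and it commutes with $z\mapsto z+1$. It therefore extends to a horizontal strip on which $f^m\circ\Phi=\Phi\circ F$. Letting $\re z\to-\infty$ gives $f^m(\alpha)=\alpha$. Since $\Psi$ is injective near $0$, the map $F$ is the translation by a lattice vector of index $m$. But the bounds on $a'-a$ force this vector to be $0$, a contradiction.
\end{proof}

We next explain how two commuting iterates produce such a torus. Let $p,m\ge1$ and let $\Lambda=\Z+\omega\Z$ be a lattice. Let $\ind:\C\to\R$ be the $\R$-linear map with $\ind1=p$ and $\ind\omega=m$. Let $Q$ be a fundamental quadrilateral for $\Lambda$, with analytic sides $e$, $e'$, $e+\omega$, $e'+1$. Suppose that $\Phi$ is holomorphic near $Q$ and that
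\begin{equation}\label{tile}
\Phi(z+1)=f^p(\Phi(z))\ \text{ near }e',\qquad\Phi(z+\omega)=f^m(\Phi(z))\ \text{ near }e.
\end{equation}
The formula $\Phi(z+\lambda)=f^{\ind\lambda}(\Phi(z))$ extends $\Phi$ to the union $\mathcal U$ of the tiles $Q+\lambda$ with $\lambda\in\Lambda$ and $\ind\lambda\ge0$. Lattice vectors of index zero are periods of $\Phi$.

\begin{lemma}\label{closing}
Let $\Pi$ be a period of $\Phi$ with $\ind\Pi=0$ and $|\Pi|>1$. Let $\Gamma\subset\mathcal U$ be either $\partial\mathcal U$ or a level line of $\ind$, and suppose that $\Gamma+\Pi=\Gamma$. If $\Phi$ is injective modulo $\Pi$ on $\Gamma\cup(\Gamma+1)$, then $\Phi^*\mu$ is not $\delta_0$-flat on $\C/\Lambda$.
\end{lemma}

\begin{proof}
Suppose that it is. Put $g=f^p$ and let $\Delta$ be the domain bounded by the Jordan curve $\Phi(\Gamma)$. As $g$ is injective on $\partial\Delta$, it is conformal on $\Delta$. Let $\Sigma$ be the region between $\Gamma$ and $\Gamma+1$, and orient $\Gamma$ so that $\Sigma$ lies on its right. The winding number of $\Phi(\Gamma+1)$ about a point, minus that of $\Phi(\Gamma)$, counts the preimages of the point in $\Sigma/\Pi\Z$.

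If $\Phi(\Gamma)$ is negatively oriented, this gives $g(\Delta)\subset\Delta$ and $\Phi(\Sigma)\subset\Delta$. Then $\Phi(\Sigma)$ lies in the Fatou set, which contradicts flatness. Hence $\Delta\subset g(\Delta)$ and $\Phi(\Sigma)\subset g(\Delta)$.

Iterating the inverse branch $g(\Delta)\to\Delta$, we extend $\Phi$ to a bounded holomorphic function on the whole left side of $\Gamma$. So $\Phi(z)=\Psi(e^{\gamma z})$, where $\gamma=\pm2\pi i/\Pi$, $\re\gamma>0$, and $\Psi$ is entire. The injectivity on $\Gamma$ gives $\Psi'(0)\ne0$. Thus $\alpha=\Psi(0)$ is a repelling fixed point of $f^p$ and $f^m$, with linearizing map $\Psi$, and $\gamma\Lambda\subset\Lambda_\alpha$. Since $|\gamma|<2\pi$, this contradicts Lemma \ref{torus}.
\end{proof}

\begin{lemma}\label{drift}
There are constants $L_0,\eta_0,\delta_1>0$, with $\eta_0<1/100$, such that the following holds. Let $0<|\tau|\le s$ and $t\ge L_0s$. Suppose that $D(x,L_0s)$ is $\delta_1$-flat, and that $g=f^p$ and $G=f^m$, with $p,m\geq1$, are univalent on $D(x,t)$ and satisfy there
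$$|g-\id-\tau|\le\eta_0|\tau|,\qquad|G-\id|\le s.$$
\begin{itemize}
\item[$(i)$] If $\Phi$ is the chart of $g$ given by {\rm(C1)}, then $|\im\Phi^{-1}(G(x))|<1/2$.
\item[$(ii)$] Unless $m=kp$ for an integer $k\le2s/|\tau|$, there is $m^*$ with $1\le m^*\le m+2ps/|\tau|$ such that $f^{m^*}$ is univalent on $D(x,t-10s)$ and $|f^{m^*}(x)-x|\le0.75|\tau|$.
\end{itemize}
\end{lemma}

\begin{proof}
The map $F=\Phi^{-1}\circ G\circ\Phi$ commutes with $z\mapsto z+1$. It extends univalently to a horizontal strip of width comparable to $t/|\tau|$.

$(i)$ Suppose that $|\im F(0)|\ge1/2$. The map $\xi$ from (C4) extends to the middle half of the strip by $\xi\circ F=\xi+\omega$. Normalize $\xi(0)=0$ and replace $\Phi$ by $\Phi\circ\xi^{-1}$. Then both relations in \eqref{tile} hold on a disk $D$ about $0$ of radius $cL_0(1+|\omega|)$, and $f^n\circ\Phi$ is univalent on $D$ for $n\le4(p+m)$. For a suitable choice of the constants, $\Phi^*\mu$ is $\delta_0$-flat on $\C/\Lambda$. Take for $Q$ the parallelogram spanned by $1$ and $\omega$.

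Let $z,z'$ lie in the zone $2(p+m)\le\ind\le4(p+m)$, and suppose that $\Phi(z)=\Phi(z')$. The germs $\Phi_1=\Phi(z+\cdot)$ and $\Phi_2=\Phi(z'+\cdot)$ are univalent on half of $D$. Both conjugate the translations by $1$ and $\omega$ to $g$ and $G$. By Koebe's theorem, $\Phi_2^{-1}\circ\Phi_1$ is defined on $D(0,10(1+|\omega|))$ and commutes with both translations. Its derivative is therefore doubly periodic, and it is the identity. So $z'-z$ is a period of $\Phi$.

The periods form a discrete group which contains a non-zero vector of index zero. This group cannot have rank two, since $\Phi$ is not constant. Let $\Pi$ be a generator; univalence on $D$ gives $|\Pi|>1$. Lemma \ref{closing}, applied to $\Gamma=\{\ind=2(p+m)\}$, gives a contradiction.

$(ii)$ Let $k$ be the integer nearest to $\re F(0)$, so that $|k|\le2s/|\tau|$. Put $G^*=g^{-k}\circ G$, using the inverse branch of $g$ close to the identity. By $(i)$ and (C2), both $G^*$ and its inverse move $x$ by at most $0.75|\tau|$. Both are univalent on $D(x,t-10s)$. By Lemma \ref{cancel}, one of them is $f^{|m-kp|}$.
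\end{proof}

\subsection{Successive closest returns}

Call a non-periodic point $x$ \emph{$\delta$-good at scale $\sigma$} if $D(x,t)$ is $\delta$-flat for all $t\le\sigma/\delta$. Below, $o(1)$ denotes a quantity which tends to $0$ with $\delta$ when all other constants are fixed.

We need the following consequence of Lemma \ref{affine}. Let $g=f^p$, and let $x$ be $\delta$-good at scale $\sigma=|g(x)-x|$. Suppose that $|g'-1|\le\eps$ on $D(x,K\sigma)$, where $K\ge10$ and $\eps K$ is small. If $f^j$ is univalent on this disk and $|f^j(x)-x|\le K\sigma/2$, then
\begin{equation}\label{slope}
|(f^j)'-1|\le\eps\,|f^j(x)-x|/\sigma+o(1)\quad\text{on }D(x,0.9K\sigma).
\end{equation}
Indeed, normalize $x=0$ and $g(x)=1$, and let $\delta\to0$. The limit of $g$ is $(1+k)z+1$ with $|k|\le\eps$. The limit $G$ of $f^j$ is affine, and $G(1)-G(0)=g(G(0))-G(0)=1+kG(0)$. The same argument applies with $x$ replaced by any point at distance $O(\sigma)$ from it.

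Fix a constant $L$ much larger than $L_0$, and let $\eps$ be much smaller than $\eta_0/L^2$. We call $(p,p')$ a \emph{pair at $x$} if, with $\sigma=|f^p(x)-x|$, the following hold:
\begin{itemize}
\item $p'$ is the first positive time with $|f^{p'}(x)-x|\le0.8\sigma$, and $p'>p$;
\item $|(f^p)'-1|\le\eps$ and $|(f^{p'})'-1|\le\eps$ on $D(x,L\sigma)$.
\end{itemize}
The displacement of $f^{p'}$ may be far smaller than $\eps\sigma$. The next lemma shows that it is nevertheless nearly constant.

\begin{lemma}\label{constant}
Let $(p,p')$ be a pair at $x$, and put $X=f^{p'}-\id$. If $x$ is $\delta$-good at scale $\sigma$ and $\delta$ is small enough, then $|X-X(x)|\le\eta_0|X(x)|$ on $D(x,0.95L\sigma)$.
\end{lemma}

\begin{proof}
Write $g=f^p$ and $h=f^{p'}$, and let $r$ be the radius of univalence of $h$. Constants in this proof may depend on $L$ and $q$. The main point is the estimate
\begin{equation}\label{doubling}
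M_1:=\max_{|z-x|\le0.98L\sigma}|X|\ \le\ C\max_{|z-x|\le\sigma}|X|=:CM_0.
\end{equation}

\emph{Cells.} The sets $f^j(D(x,\sigma/10))$, $0\le j<p'$, are pairwise disjoint. Otherwise Lemma \ref{cancel} gives $0<i<p'$ and a point of $D(x,\sigma/10)$ which $f^i$ maps into this disk. Since $f^i$ commutes with $g$, its derivative there is close to $1$. So $|f^i(x)-x|\le0.3\sigma$, against the definition of $p'$.

Consider the cells $C_j=f^j(D(x,0.99L\sigma))$, $0\le j<p'$. On $C_j$, the function $|g-\id|$ is comparable to $\sigma|(f^j)'(x)|$. So cells which meet have comparable sizes, and the cells have bounded overlap. From $h\circ f^j=f^j\circ h$ and Koebe's theorem we get, for $|z-x|<0.99L\sigma$ and with absolute constants,
$$X(f^j(z))=(1+O(1/L))(f^j)'(z)X(z).$$
For the same reason, $|X|/r$ and $|X'|$ are $O(1/L)$ on the cells.

\emph{Zeros.} Fix a small absolute constant $\eta$. We may assume that $L$ was chosen so large that the cells lie in $\{|X|<\eta r\}$ and satisfy $|X'|\le\sqrt\eta$. Let $U$ be the union of the components of $\{|X|<\eta r\}$ which contain cells. By Lemma \ref{metric}$(ii)$, $|X'|\le1/8$ on $U$. So Lemma \ref{metric}$(i)$ applies on $U'=\bigcup_{z\in\overline U}D(z,cr(z))$ and gives
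$$\int_{U'}r^{-2}\,dA\le Cp'.$$
Hence $U$ is bounded, and $\partial U$ is covered by at most $Cp'$ disks $D(z,cr(z))$ with $z\in\partial U$. For such $z$ we have $|X(z)|=\eta r(z)$ and $|X|\le Cr(z)$ on $D(z,r(z)/2)$. By compactness, the integral of $|X'/X|$ over $D(z,r(z)/4)$ is at most $Cr(z)$. Now test $\Delta\log|X|$ against the function $\max\{0,1-\dist(\cdot,U)/(cr)\}$, whose gradient is $O(1/r)$. This shows that $X$ has at most $Cp'$ zeros in $U$, counted with multiplicity.

\emph{Energy.} Let $Z$ consist of $P_{2p'}$ and the points $f^j(x)$ and $f^j(x+\sigma)$ with $0\le j<p'$. Put $u=-\log(\rho_Z|X|)$. By Lemma \ref{metric}, $u\le C$ on $\partial U$. On $U\setminus Z$, the measure $-\Delta u$ is $\rho_Z^2\,dA$ plus a mass $2\pi$ at each zero of $X$. At a point of $Z$, the function $u$ tends to $-\infty$ unless $X$ vanishes there. In that case $u$ tends to $+\infty$, with a mass of at most $2\pi$ times the multiplicity. For $a>\sup_{\partial U}u$ and $T>0$, Green's formula therefore gives
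\begin{equation}\label{energy}
\int_U|\nabla u_{a,T}|^2\le CTp',\qquad u_{a,T}=\min\{(u-a)^+,T\}.
\end{equation}

By the maximum principle, $|X|\ge M_1$ on a continuum joining the circles $|z-x|=0.98L\sigma$ and $|z-x|=0.99L\sigma$. The two added points of $Z$ in $C_j$ give $\rho_Z\ge c/(\sigma|(f^j)'(x)|)$ on $C_j$. So $u\le a:=\log(\sigma/M_1)+C$ on the image of this continuum in each cell. Since $M_1\le\sigma$, we can take $a>\sup_{\partial U}u$.

On the other hand, at least half of the disjoint sets $f^j(D(x,\sigma/10))$ contain at most $C$ points of $Z$. For each of these, $u\ge\log(\sigma/M_0)-C$ on the image of some disk of radius $c\sigma$ in $D(x,\sigma/10)$. Take $T=\log(M_1/M_0)-C$, assuming that this is positive. By conformal invariance, $u_{a,T}$ has energy at least $cT^2$ in each such cell. With \eqref{energy} and the bounded overlap we get $T\le C$. This proves \eqref{doubling}.

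\emph{Conclusion.} Normalize $x=0$ and $g(x)=1$, and let $\delta\to0$. By \eqref{doubling}, $X/M_1$ converges on $D(0,0.98L)$ to a function $Y\not\equiv0$. If $M_1\not\to0$, then $Y$ is affine by Lemma \ref{affine} applied to $h$. If $M_1\to0$, then suitable iterates of $h$ converge to the small-time maps of the flow of $Y$. These are affine by Lemma \ref{affine}, so again $Y$ is affine. The limit of $g$ is $(1+k)z+1$ with $|k|\le\eps$, and $Y\circ g=g'Y$ because $g$ and $h$ commute. Thus $Y(z)=Y(0)(1+kz)$, and the lemma follows.
\end{proof}

\begin{lemma}\label{porous}
Suppose that there is a pair at $x$, that $x$ is $\delta$-good at its scale $\sigma$, and that $\delta$ is small enough. Then $x\in\Acc(x)$, and $x$ is not a Lebesgue density point of $\Acc(x)$.
\end{lemma}

\begin{proof}
Let $(p_k,p_{k+1})$ be a pair at $x$, and put $\sigma_k=|f^{p_k}(x)-x|$. By Lemma \ref{constant} we can apply Lemma \ref{drift}$(ii)$ with $g=f^{p_{k+1}}$, $G=f^{p_k}$, $s=2\sigma_k$ and $t=0.95L\sigma_k$. It shows that there is a first positive time $p_{k+2}$ at which the orbit of $x$ is within $0.8\sigma_{k+1}$ of $x$. It also shows that $f^{p_{k+2}}$ is univalent on $D(x,0.9L\sigma_k)$, and that
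\begin{equation}\label{times}
p_{k+1}<p_{k+2}\le(1+4\sigma_k/\sigma_{k+1})\,p_{k+1}.
\end{equation}
By \eqref{slope}, $(p_{k+1},p_{k+2})$ is again a pair. We obtain an infinite sequence with $\sigma_{k+1}\le0.8\sigma_k$. In particular $x\in\Acc(x)$.

Put
$$O_k=\bigcup_{0\le j<p_{k+1}}f^j(D(x,25\sigma_k)).$$
For $l\le1+4\sigma_k/\sigma_{k+1}$, the map $f^{lp_{k+1}}$ sends $D(x,25\sigma_{k+1})$ into $D(x,25\sigma_k)$. By \eqref{times}, $O_{k+1}\subset O_k$. So every $O_k$ contains the whole orbit of $x$.

Suppose that $0<j<p_{k+1}$ and that $f^j(D(x,25\sigma_k))$ meets $D(x,100\sigma_k)$. Since $f^j$ commutes with $f^{p_k}$, its derivative near $x$ is close to $1$, and $|f^j(x)-x|\le130\sigma_k$. By \eqref{slope}, Lemma \ref{drift}$(i)$ applies with $g=f^{p_k}$, $G=f^j$ and $s=200\sigma_k$. Hence $O_k\cap D(x,100\sigma_k)$ lies within $30\sigma_k$ of the line through $x$ and $f^{p_k}(x)$. This holds for all $k$, so $x$ is not a density point of $\Acc(x)$.
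\end{proof}

\subsection{Proof of Proposition \ref{noid}}

Choose $R$ much larger than $L$, and take $H$ from Lemma \ref{return}. Then choose $M$ very large in terms of all previous constants, and $\eps$ much smaller than $\eta_0/M^2$.

Suppose that the proposition fails. By the Hardy--Littlewood maximal inequality, for every $\delta>0$ there are then $x_0$ and $p$ with the following property. The point $x_0$ is $\delta$-good at scale $\sigma=|f^p(x_0)-x_0|$, and $|(f^p)'-1|\le\eps$ on $D(x_0,M\sigma)$. For the given $x_0$, take the \emph{least} such $p$. Let $\Phi$ be the chart of $g=f^p$ given by (C1). For small $\delta$, Lemma \ref{return} applies to $\Phi$.

Let $\mathcal R=\Phi(\{|\re z|\le5,\ |\im z|\le H+5\})$. We claim that there are $\zeta\in\mathcal R$ and $m^*\ge1$ such that
\begin{equation}\label{claim}
f^{m^*}\text{ is univalent on }D(\zeta,2L\sigma)\quad\text{and}\quad|f^{m^*}(\zeta)-\zeta|\le0.76\sigma.
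\end{equation}

A \emph{return} is a relation $f^m(\Phi(z))=\Phi(z')$ between two points of $\mathcal R$, with $m\ge1$, which is not of the trivial form $m=kp$, $z'=z+k$. Call it \emph{short} if $m\le20p$. Call it \emph{close} if $|\im(z'-z)|\le2$ and $f^m$ is univalent on $D(\Phi(z),R\sigma/20)$. For a short return, $f^m$ is univalent on $D(\Phi(z),M\sigma/2)$. So if there is a short or a close return, then \eqref{slope} and Lemma \ref{drift}$(ii)$ give \eqref{claim}; we take $s=3H\sigma$ or $s=20\sigma$, respectively.

Assume now that there are no short or close returns. Let $\zeta=\Phi(a)$ be the point given by Lemma \ref{return}. Let $m$ be its first return time to $W$, and write $f^m(\zeta)=\Phi(b)$. Then $m>20p$ and $|\im(b-a)|>2$. The map $F=\Phi^{-1}\circ f^m\circ\Phi$ extends to a horizontal strip of width comparable to $R$ about $a$. Put $e=[a,a+1]$ and $e'=[a,b]$. In the coordinate $\xi$ of (C4), the quadrilateral with sides $e$, $e'$, $F(e)$, $e'+1$ is a tile as in \eqref{tile}, and the line field on the torus is $\delta_0$-flat. Let $\Pi$ generate the lattice vectors of index zero. Then $|\Pi|\ge|\im\omega|>1$. We check that $\Phi$ is injective modulo $\Pi$ on $\Gamma\cup(\Gamma+1)$, where $\Gamma=\partial\mathcal U$.

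This set consists of the edges $e+\lambda$ with $0\le\ind\lambda<m+p$ and the edges $e'+\lambda$ with $0\le\ind\lambda<2p$. By Lemma \ref{cancel}, a coincidence of values on two edges gives
$$f^n(\Phi(z))=\Phi(z'),\qquad z,z'\in e\cup e',$$
where $0\le n<m+p$ is the difference of the indices. We must show that $\xi(z')-\xi(z)$ is a lattice vector of index $n$. If $n\le20p$, this holds because there are no short returns.

If $n>20p$, then $z\in e$. By Koebe's theorem, $f^n(\zeta)=\Phi(w)$ with $|\re w|\le3$ and $|\im(w-z')|\le0.1$. Put $k=\lfloor\re w\rfloor$ and $n'=n-kp$. By Lemma \ref{cancel}, $f^{n'}(\zeta)=\Phi(w-k)$. If $n'>m$, there is a short return from $f^m(\zeta)$ to $f^{n'}(\zeta)$. If $n'<m$, then $|\im w|>H$ by the choice of $m$. Since $\im z'$ lies between $\im a$ and $\im b$, one of these is within $0.2$ of $\im w$. This gives a close return from $\zeta$ to $f^{n'}(\zeta)$, or from $f^{n'}(\zeta)$ to $f^m(\zeta)$. Hence $n'=m$ and $z'=F(z)+k$, as required. We have reached a contradiction with Lemma \ref{closing}, and \eqref{claim} is proved.

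By the maximal inequality, $E\cap D(\zeta,\sigma/1000)$ contains a set of positive area of points $x$ which are $o(1)$-good at scale $2\sigma$. By \eqref{claim} and \eqref{slope}, for each such $x$ there is a first positive time $p'\le m^*$ with $|f^{p'}(x)-x|\le0.8|f^p(x)-x|$. If $p'<p$, then $f^{p'}$ is univalent on $D(x_0,M\sigma)$. By \eqref{slope}, it moves $x_0$ by at most $0.85\sigma$, and its derivative is within $\eps$ of $1$ on $D(x_0,0.9M\sigma)$. This contradicts the minimality of $p$. So $p'>p$, and by \eqref{slope} again, $(p,p')$ is a pair at $x$.

By Lemma \ref{ergodic}, $\Acc(x)$ is one and the same set for all $x$ in a subset of positive area. By Lemma \ref{porous}, all these points belong to that set, and none is a density point of it. This contradicts the Lebesgue density theorem. \qed

\section{Speiser functions carry no line fields}

\subsection{Inner functions}\label{sinner}

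Let $\varphi:\D\to\D$ be holomorphic with $\varphi(0)=0$. It is \emph{inner} if its boundary values have modulus one almost everywhere. Equivalently, it sends almost every Brownian path to a path tending to $\partial\D$. We call $\varphi$ \emph{elementary} if, up to automorphisms of $\D$ on both sides, it is $z^d$ with $d\ge1$ or the universal covering of $\D\setminus\{0\}$. Elementary maps are inner, and so are compositions of inner functions. Put
$$u_\varphi(z)=\log\frac{1-|\varphi(z)|^2}{1-|z|^2},\qquad E_r(\varphi)=\frac1{2\pi}\int_0^{2\pi}u_\varphi(re^{it})\,dt.$$

\begin{lemma}\label{entropy}
For $0<r<1$ the following hold.
\begin{itemize}
\item[$(i)$] $E_r(\theta\circ\varphi)\le E_r(\theta)+E_r(\varphi)$.
\item[$(ii)$] $E_r(\varphi)\le(1-|\varphi'(0)|^2)/(1-r)$.
\item[$(iii)$] If $\varphi$ is elementary with singular value $v\ne0$, then $E_r(\varphi)\le\log(1/|v|)$.
\end{itemize}
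Moreover, if $E_r(\varphi)=o(\log\frac1{1-r})$ as $r\to1$, then $\varphi$ is inner.
\end{lemma}

\begin{proof}
By the Schwarz--Pick lemma, $u_\theta$ is non-negative and subharmonic. Since $u_{\theta\circ\varphi}=u_\varphi+u_\theta\circ\varphi$, part $(i)$ follows from Littlewood's subordination theorem. Part $(ii)$ follows from Jensen's inequality, as the mean of $|\varphi|^2$ on $|z|=r$ is at least $r^2|\varphi'(0)|^2$.

For $(iii)$, let $|v|=e^{-a}$. If $\varphi$ has degree $d$, write it as $M_2\circ z^d\circ M_1$. For an automorphism $M$ the function $u_M=\log|M'|$ is harmonic, and $u_{z^d}\le\log d$. Therefore
$$E_r(\varphi)\le\log\frac{d(1-e^{-2a/d})}{1-e^{-2a}}\le\log\frac{2a}{1-e^{-2a}}\le a.$$
The case of infinite degree follows by letting $d\to\infty$.

Finally, $u_\varphi(re^{it})/\log\frac1{1-r}\to1$ wherever the radial limit of $\varphi$ lies in $\D$. Now apply Fatou's lemma.
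\end{proof}

\begin{lemma}\label{galois}
Let $\Omega\subsetneq\C$ be simply connected, and let $\Theta:\Omega\to\D$ be inner when composed with a Riemann map. Suppose that every local solution of $\Theta\circ\gamma=\Theta$ is real-affine. Then one of the following holds.
\begin{itemize}
\item[$(i)$] $\Theta$ induces an isomorphism $\Omega/\Gamma\to\D$, where $\Gamma$ is trivial, or is generated by one or by two maps of the form $z\mapsto b-z$.
\item[$(ii)$] $\Omega$ contains a half-plane, and the fibres of $\Theta$ are the orbits of a translation.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\gamma$ be a local solution. Then $\Theta\circ\gamma=\Theta$ on a component $\Omega_1$ of $\Omega\cap\gamma^{-1}(\Omega)$. Suppose that $\Omega_1\ne\Omega$. Since $\Omega_1$ is simply connected, $\partial\Omega_1\cap\Omega$ has positive harmonic measure in $\Omega_1$. Its image under $\gamma$ lies in $\partial\Omega$. So with positive probability, a Brownian path in $\gamma(\Omega_1)$ reaches $\partial\Omega$ while $\Theta$ tends to a point of $\D$ along it. This is impossible. Applying the same argument to $\gamma^{-1}$ we get $\gamma(\Omega)=\Omega$.

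The local solutions thus form a discrete group $\Gamma$ of automorphisms of $\Omega$, and $\Theta$ embeds $\Omega/\Gamma$ in $\D$. By Frostman's theorem the omitted set is polar. As a solvable Fuchsian group, $\Gamma$ is cyclic or infinite dihedral. Its non-trivial elements of finite order have the form $z\mapsto b-z$. If $\Gamma$ is finite or dihedral, then $\Omega/\Gamma$ is simply connected and $(i)$ holds.

Otherwise $\Omega/\Gamma$ is doubly connected, and so it is a punctured disk. If the generator were a dilation, then $\Omega/\Gamma$ would be an essential annulus in a compact torus and would have finite modulus. So the generator is a translation. An essential annulus of infinite modulus in a cylinder contains a neighbourhood of an end, which gives $(ii)$.
\end{proof}

\begin{lemma}\label{psh}
Let $G\subset\D$ be open, let $g:G\to\D$ be holomorphic, and put $t(z)=|z-g(z)|/|1-\bar zg(z)|$. The function $\beta=-(1-t^2)^{1/4}$ takes values in $[-1,0]$ and satisfies
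$$\Delta\beta\ge\frac{t^2(1-t^2)^{1/4}}{2(1-|z|^2)^2}.$$
\end{lemma}

\begin{proof}
By invariance we may assume that $z=0$ and $g(0)=t\geq0$. Put $B=g'(0)/(1-t^2)$ and
$$F=1-t(z)^2=\frac{(1-|z|^2)(1-|g|^2)}{|1-\bar zg|^2}.$$
At $0$ one computes
$$\partial\log F=t(1-B),\qquad-\partial\bar\partial\log F=(1-t^2)|1-B|^2+t^2(1+|B|^2).$$
Now use $\Delta\beta=F^{1/4}\big(-\partial\bar\partial\log F-\tfrac14|\partial\log F|^2\big)$ and $|1-B|^2\le2(1+|B|^2)$.
\end{proof}

\subsection{Choosing a scale and a time}

By Theorem \ref{escape}, there is a Lebesgue point $x\in E$ of $\mu$ whose orbit has a finite accumulation point $w$. We fix $x$ and $w$.

\begin{lemma}
There is a closed set $A\subset\C$ with $f(A)\subset A$, avoided by the orbit of $w$, such that $A\cup\{\infty\}$ is a non-degenerate continuum.
\end{lemma}

\begin{proof}
We use the usual fundamental domains. Let $D$ be a disk about $0$ containing $V$ and $f(0)$, so large that $|zf'(z)/f(z)|\ge2$ whenever $f(z)\notin D$; see \cite[Lemma 1]{EL92}. Join $\partial D$ to $\infty$ by an arc which avoids the closures of the tracts. Let $Y$ be the complement of $\overline D$ and this arc. All but finitely many components $F$ of $f^{-1}(Y)$ satisfy $\overline F\subset Y$.

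For such an $F$, let $\psi:Y\to F$ be the inverse branch and put $A_F=\bigcap_k\psi^k(\overline F)$. This set is forward invariant, and $A_F\cup\{\infty\}$ is a nested intersection of continua. Since $\psi$ halves lengths in the metric $|dz|/|z|$, its orbits converge to a finite point, which lies in $A_F$. The sets $A_F$ are pairwise disjoint, so the orbit of $w$ meets at most one of them.
\end{proof}

Put $A_n=f^{-n}(A)$ and $S_n=\C\setminus A_n$. The sets $A_n$ increase and contain neither $x$ nor $w$. By Montel's theorem, $\dist(z,A_n)\to0$ uniformly on compact subsets of $\J(f)$. By the maximum principle, all components of $S_n$ are simply connected. Let $\rho_n$ and $d_n$ be the hyperbolic density and distance in $S_n$, with $d_n=\infty$ between different components. Then $\rho_n(z)$ is comparable to $1/\dist(z,A_n)$.

For $y\in S_{n+m}$, the map $f^m$ sends the component of $S_{n+m}$ containing $y$ into the component of $S_n$ containing $f^m(y)$. Read in Riemann maps centred at these two points, it becomes a self-map $\varphi[y,n,m]$ of $\D$ fixing $0$, defined up to rotations. We measure its size by
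$$\|\varphi\|=\max_{|z|\le1/2}|\varphi(z)|.$$

We now fix a threshold for the size. Pass to a subsequence of $n$ such that, for each $v\in V\setminus\bigcup_nA_n$, the functions $\mu(v+\dist(v,A_n)z)$ converge weak-$*$ to a function $\mu_v$. Choose $r_0\in(0,1)$ with this property:
\begin{equation}\label{rzero}
\parbox{0.82\textwidth}{if $\mu_v$ has a continuous version on some punctured neighbourhood of $0$, then it has one on $D(0,r_0)\setminus\{0\}$.}
\end{equation}
Let $\kappa=c_0r_0$, where $c_0>0$ is a sufficiently small absolute constant.

Since $x$ is a density point of $\J(f)$, there is $s_*>0$ such that $D(y,s/2)$ meets $\J(f)$ whenever $|y-x|\le2s\le2s_*$. Given $n$, call $(y,m)$ \emph{admissible} if its \emph{scale} $s=\dist(y,A_{n+m})$ satisfies $0<s\le s_*$ and $|y-x|\le2s$. Call it \emph{bad} if, in addition, $\|\varphi[y,n,m]\|\le\kappa$. As $n\to\infty$, the numbers $s$, $|y-x|$ and $\dist(y,A_n)$ tend to $0$ uniformly over admissible pairs.

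For every $n$ there is a bad pair. Otherwise take $m\to\infty$ with $f^m(x)\to w\in S_n$, and let $s\to0$ be the scale of $(x,m)$. The maps $f^m(x+sz)$ converge on $\D$ to a non-constant map, which pulls $\mu$ back to a constant line field. This contradicts Lemma \ref{nocont}.

For each large $n$ choose a bad pair $(y,m)$ whose scale $s$ is at least half the supremum of the scales of bad pairs. For this $y$, take $m$ minimal; this can only increase the scale. We suppress the dependence on $n$ and write
$$T=n+m,\qquad y_j=f^j(y),\qquad s_j=\dist(y,A_{n+j})\qquad(0\le j\le m).$$
The numbers $s_j$ decrease to $s_m=s$. All pairs $(y,j)$ are admissible, so
\begin{equation}\label{nondeg}
\|\varphi[y,n,j]\|>\kappa\qquad(0\le j<m).
\end{equation}
These maps therefore lie in a compact family of non-constant maps. In particular, for $j<m$ the valence of $f^j$ on $D(y,s_j/2)$ is bounded independently of $n$ and $j$. Finally put
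$$\varphi_j=\varphi[y,T-j,j],\qquad\theta_j=\varphi[y_{j-1},T-j,1],$$
so that $\varphi_j=\theta_j\circ\dots\circ\theta_1$ and $\|\varphi_m\|\le\kappa$.

We now let $n\to\infty$. In the coordinate $(z-y)/s$, the line field converges to a constant. The component of $S_T$ containing $y$ converges to a simply connected domain $\Omega$ with $\D\subset\Omega\ne\C$. We identify $\Omega$ with $\D$ by the limit of the Riemann maps. A \emph{limit of $\varphi_j$}, or of $\theta_j$, means a limit along any choice of $j=j(n)$.

\subsection{The limits are inner}

We first look at a single step. Put
$$\eps_j=\exp(-d_{T-j}(y_j,V)),\qquad\hat\eps_j=\exp(-d_n(y_j,V)),$$
where singular values outside the component of $y_j$ are ignored. Then $\eps_j\le\hat\eps_j$.

\begin{lemma}\label{step}
There are $\eps_*,C>0$, depending only on $q$, such that the following hold.
\begin{itemize}
\item[$(i)$] If $\eps_j\le\eps_*$, then $|\theta_j'(0)|\ge\exp(-C\eps_j^2)$. If $\hat\eps_j\le\eps_*$, the same bound with $\hat\eps_j$ holds for $\varphi[y_{j-1},N,1]$ whenever $n\le N\le T-j$.
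\item[$(ii)$] Every limit of $\theta_j$ is elementary or zero. If it is zero, then some automorphism of $\D$, either parabolic or of order three, is a locally uniform limit of maps $\gamma_n$ with $\theta_j\circ\gamma_n=\theta_j$.
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ The map $\theta_j$ has at most $q$ singular values, each within $2\eps_j$ of $\partial\D$. Join them radially to $\partial\D$. The inverse branch of $\theta_j$ fixing $0$ is defined on the slit disk. The slits have harmonic measure $O(\eps_j)$, and $-\log|z|=O(\eps_j)$ on them. So the slit disk has conformal radius at least $\exp(-C\eps_j^2)$, and the Schwarz lemma applies. The second statement has the same proof.

$(ii)$ Suppose that $d_n(y_j,v)$ stays bounded for some $v\in V$. Since $D(y,s/2)$ meets $\J(f)$, there are Julia points at bounded $d_n$-distance from $v$. This forces $\dist(v,A_n)\to0$. Hence at most one singular value of $\theta_j$ stays in a compact subset of $\D$. If none does, the limit is a rotation by $(i)$.

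Otherwise, $\theta_j$ has a single singular value $v_n$ in $D(0,r_n)$, where $r_n\to1$. The component of $\theta_j^{-1}(D(0,r_n))$ containing $0$ contains $D(0,r_n)$. On it, $\theta_j$ is the quotient by a cyclic elliptic or parabolic group. If the order of the group stays bounded, or if $v_n\not\to0$, the limit is elementary. In the remaining case the limit is zero and the generators tend to the identity. Suitable powers then converge to an element of order three if the fixed points stay in a compact subset of $\D$, and to a parabolic element otherwise.
\end{proof}

The composition $\varphi_j$ has unboundedly many factors. To control it we must show that the points $y_j$ are sparse, as seen from the singular values. Fix $K>1$ and consider the interval of times
$$I=\{j<m:\ s_j\le Ks\}.$$
In the next two lemmas, $n$ is large and constants may depend on $K$ and $\kappa$. By \eqref{nondeg}, the maps $f^j:D(y,s)\to S_n$ with $j\in I$, normalized by Riemann maps, lie in a compact family of non-constant maps.

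\begin{lemma}\label{separate}
For distinct $j,j'\in I$ we have
$$\max_{|z-y|\le s/2}d_n(f^j(z),f^{j'}(z))\ge c.$$
Consequently, a hyperbolic unit ball of $S_n$ contains $y_j$ for at most $C$ values of $j\in I$.
\end{lemma}

\begin{proof}
Otherwise there are $j<j'$ such that $f^j$ and $f^{j'}$, in the same rescaled coordinates, have the same non-constant limit $F$. Near the image of a non-critical point of $F$, the maps $f^{j'-j}$ converge to the identity, and the line field converges to a continuous one. On a small disk this contradicts Proposition \ref{noid}. The second statement follows by compactness.
\end{proof}

Hyperbolic balls of radius $R$ have area $O(e^R)$. So at most $C/t$ times $j\in I$ satisfy $\hat\eps_j\ge t$, and
\begin{equation}\label{squares}
\sum_{j\in I}\min\{t,\hat\eps_j\}^2\le Ct\qquad(0<t\le1).
\end{equation}
This bounds the sum of those $\eps_j$ which exceed $t$ by $C\log(1/t)+C$, which just fails to be enough. The following improvement is the key estimate.

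\begin{lemma}\label{sparse}
Let $I'\subset I$ be an interval on which $\hat\eps_j\le\eps_*$. For every $\eta>0$ there is $C_\eta$, independent of $n$ and $I'$, such that
$$\sum_{j\in I',\ \eps_j\ge t}\eps_j\le\eta\log(1/t)+C_\eta\qquad(0<t<1).$$
\end{lemma}

\begin{proof}
It is enough to sum over those $j$ for which $\eps_j$ is realized by a given $v\in V$. Let $W$ be the component of $S_n$ containing $v$. Fix a large number $D$. Call $j\in I'$ \emph{lonely} if $d_n(y_j,y_{j'})>D$ for all $j'\in I'$ with $j'>j$. If instead $d_n(y_j,y_{j'})\le D$, call $j'-j$ a \emph{gap} of $j$.

\emph{Lonely times.} The balls of radius $D/2$ about the lonely points $y_j$ are disjoint, and their area is at least $ce^{D/2}$. The Green function $g_W(v,\cdot)$ is harmonic on all but at most one of them, and $g_W(v,y_j)\ge\eps_j$. Its integral over the ball of radius $R$ about $v$, with respect to hyperbolic area, is $O(R)$. By the mean value property, the lonely times contribute at most
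$$Ce^{-D/2}(\log(1/t)+D)+1.$$
We choose $D$ so that $Cqe^{-D/2}\le\eta$. It remains to show that the other times contribute a bounded amount. Constants may now depend on $D$.

\emph{There are boundedly many gaps.} Write $I'=[j_1,j_2]$. For $j\le j'$ in $I'$ put
$$e(j,j')=\log\frac{\rho_{n+j'-j}(y_j)}{\rho_n(y_j)}\ge0,\qquad a_j=\log\big(\rho_n(y_j)\,|(f^{j-j_1})'(y_{j_1})|\big).$$
The hyperbolic derivative of $f^{j'-j}:S_{n+j'-j}\to S_n$ at $y_j$ equals $\exp(a_{j'}-a_j-e(j,j'))$. By Lemma \ref{step}$(i)$, it lies between $\exp(-C\sum_{j<i\le j'}\hat\eps_i^2)$ and $1$. Hence the sequence $b_j=a_j+C\sum_{j_1<i\le j}\hat\eps_i^2$ is non-decreasing, and
$$e(j,j')\le b_{j'}-b_j,\qquad b_{j_2}-b_{j_1}\le e(j_1,j_2)+C,$$
where we used \eqref{squares}. Also $e(j_1,j_2)\le C$, because $f^{j_1}(D(y,s))$ lies in $S_{T-j_1}$ and contains a $d_n$-ball of definite radius about $y_{j_1}$.

We can therefore divide $I'$ into boundedly many intervals on each of which $e(\cdot,\cdot)$ is smaller than a prescribed constant. Choose this constant so small that the following holds whenever $j'$ lies in an interval with right end $i$: the $d_n$-ball of radius $2D$ about $y_{j'}$ lies in $S_{n+i-j'}$. This is possible, since removing a point of that ball increases the density at its centre by a definite factor. Then $f^{i-j'}$ maps the ball into $S_n$. If $p=j'-j$ is a gap of $j$, the Schwarz lemma gives $d_n(y_{i-p},y_i)\le C$. By Lemma \ref{separate}, there are only boundedly many such $p$ for each $i$.

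\emph{A fixed gap.} Fix $p$, and consider the times $j$ in our sum with gap $p$. We have $T-j\ge n+p$. So all the sets $f^j(D(y,s))$ lie in the component $G\subset W$ of $S_{n+p}$ which contains $v$, and $f^p(G)\subset W$. Identify $W$ with $\D$ and apply Lemma \ref{psh} to $f^p:G\to W$. Since $\beta$ is subharmonic with values in $[-1,0]$, the Riesz decomposition gives
$$\int_Gg_G(v,z)\,\Delta\beta(z)\,dA\le2\pi.$$
By Lemma \ref{separate} and compactness, there is a set $B_j\subset f^j(D(y,3s/4))$, of hyperbolic area at least $c$ in $W$, on which $c\le d_n(z,f^p(z))\le C$. Thus $\int_{B_j}\Delta\beta\,dA\ge c$. The sets $B_j$ have bounded overlap, and $g_G(v,\cdot)\ge c\eps_j$ on $B_j$. Hence the sum of $\eps_j$ over the times with gap $p$ is bounded.
\end{proof}

\begin{proposition}\label{inner}
Every limit of $\varphi_j$ with $j<m$ is a non-constant inner function.
\end{proposition}

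\begin{proof}
Fix a large $K$. Let $k$ be the last time $\le j$ with $s_k>Ks$, or $k=0$ if there is none. Then $\varphi_j=\psi\circ\varphi_k$, where $\psi=\theta_j\circ\dots\circ\theta_{k+1}$ involves only times in $I$.

We first show that the limit of $\psi$ is inner. We may assume that $k<j$. Then $j\in I$, so the limit of $\varphi_j$ is non-constant by \eqref{nondeg}. Hence no factor of $\psi$ tends to zero. There are boundedly many factors $\theta_i$ with $\hat\eps_i>\eps_*$, and their limits are elementary by Lemma \ref{step}.

Let $\chi$ be the limit of the composition over an interval $I'$ between such factors. Fix $r=1-t$. There are boundedly many $i\in I'$ with $\eps_i\ge t$. Their limits are elementary and satisfy $E_r\le C\lim\eps_i$, by Lemma \ref{entropy}$(iii)$. The other factors satisfy $E_r(\theta_i)\le C\eps_i^2/t$, by Lemmas \ref{entropy}$(ii)$ and \ref{step}$(i)$. Subadditivity, \eqref{squares} and Lemma \ref{sparse} give
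$$E_r(\chi)\le C\eta\log\frac1{1-r}+C_\eta'$$
for every $\eta>0$. So $\chi$ is inner, and so is the limit of $\psi$.

Now consider $\varphi_k$. The valence of $f^k$ on $D(y,Ks/2)$ is bounded. Rescale the target about $y_k$ by the diameter of $f^k(D(y,s/2))$. Then $f^k$ converges on $D(0,K/2)$ to a non-constant map $F$. Since $f^{-k}(A_{T-k})=A_T$, this diameter is comparable to $\dist(y_k,A_{T-k})$. So the component of $S_{T-k}$ containing $y_k$ converges to a domain $\Omega'\ne\C$, and the limit of $\varphi_k$ is a non-constant map $\Omega\to\Omega'$ which continues $F$. Moreover, $F$ maps $\partial\Omega\cap D(0,K/2)$ outside $\Omega'$, because $f^k(A_T)\subset A_{T-k}$.

The complement of $\Omega$ joins the unit circle to $\infty$. By Beurling's estimate, a Brownian path from $0$ leaves $\Omega$ before leaving $D(0,K/4)$ with probability at least $1-CK^{-1/2}$, where $C$ is absolute. On this event its image under $\lim\varphi_k$ tends to the boundary. As $\lim\psi$ is inner, conformal invariance of Brownian motion shows that the same holds almost surely for $\lim\varphi_j$. Since $K$ is arbitrary, $\lim\varphi_j$ is inner.
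\end{proof}

\subsection{Proof of Theorem \ref{nolf}}

\emph{Step 1: no half-planes.} Let $j\le m$. Let $\Theta:\Omega\to\D$ be an inner function such that every local solution of $\Theta\circ\gamma=\Theta$ at non-critical points is a limit of rescaled local solutions of $f^j\circ\gamma_n=f^j$. The maps $\gamma_n$ preserve the line field, so $\gamma$ is real-affine by Lemma \ref{affine}. We claim that case $(i)$ of Lemma \ref{galois} holds.

Otherwise $\Omega$ contains a half-plane and $\Theta$ has a period $\tau$. Choose $l$ with $0.6^l\le\kappa$. Choose $z$ so far inside the half-plane that $D(z,0.9|z|)\subset\Omega$ and $|z|>100(1+l|\tau|)$. Put $y'=y+sz$. For large $n$, the pair $(y',j)$ has scale at least $0.8|z|s$, and it is admissible. The function $f^j$ takes the value $f^j(y')$ near each of the points $y+s(z+i\tau)$, $i=0,\dots,l-1$. So $\varphi[y',n,j]$ has $l$ zeros in $D(0,0.1)$, and its size is at most $0.6^l$. Thus $(y',j)$ is a bad pair of scale greater than $2s$. This contradicts the choice of $(y,m)$.

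\smallskip
\emph{Step 2: the last factor.} Suppose that $\theta_m\to0$. Let $\gamma$ be the automorphism from Lemma \ref{step}$(ii)$, and let $\pi$ be the elementary map which is the quotient by $\gamma$. By Proposition \ref{inner}, $\Theta=\pi\circ\lim\varphi_{m-1}$ is inner, and Step 1 applies to it with $j=m$. So $\Theta$ is onto and has local degree at most two. But $\pi$ either omits a value or takes some value only with multiplicity three. This is a contradiction.

Hence the limit of $\theta_m$ is elementary. It follows that every limit of $\varphi_j$, with $j\le m$, is inner. By Step 1 it is the quotient by a group $\Gamma_j$ as in Lemma \ref{galois}$(i)$.

Put $\varphi=\lim\varphi_m$ and $\Gamma=\Gamma_m$. If $\varphi$ had at most one critical value in $D(0,5\kappa)$, it would be proper of degree at most two from a neighbourhood of $0$ onto this disk. That would give $\|\varphi\|\ge5\kappa/4$, whereas $\|\varphi\|\le\kappa$. So $\Gamma$ is infinite dihedral, and both critical values of $\varphi$ lie in $D(0,5\kappa)$.

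\smallskip
\emph{Step 3: the dihedral case.} Let $z\mapsto z+\tau$ generate the translations in $\Gamma$. Choose a small closed disk $B\subset\Omega$ whose images under $\Gamma$ are pairwise disjoint. Let $j$ be the first time at which $\varphi_j(B)$ meets $\varphi_j(B+\tau)$. By Hurwitz's theorem, $1\le j\le m$ for large $n$.

The groups of the limits of $\varphi_{j-1}$ and $\varphi_j$ satisfy $\Gamma_{j-1}\subset\Gamma_j\subset\Gamma$. The translation by $\tau$ belongs to $\Gamma_j$ and, by Hurwitz's theorem, not to $\Gamma_{j-1}$. Being infinite, $\Gamma_j$ is dihedral, so $\Gamma_j=\Gamma$. Thus $\lim\varphi_j$ equals $\varphi$ up to a rotation. The limit of $\theta_j$ is elementary, onto and not injective. Its critical value comes from some $v\in V$, and is one of the two critical values of $\lim\varphi_j$.

We next show that $\dist(v,A_{T-j})$ is comparable to $\dist(v,A_n)$. This is trivial if $j=m$. If $j<m$, then $f^j$ has bounded valence on $D(y,s_j/2)$, whereas $\lim\varphi_j$ has infinite valence. So $s_j/s$ is bounded. By \eqref{nondeg},
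$$\dist(y_j,A_n)\le C\diam f^j(D(y,s/2))\le C\dist(y_j,A_{T-j}).$$
Since $d_{T-j}(y_j,v)$ is bounded, the same comparison holds at $v$.

In the target coordinate $(z-v)/\dist(v,A_n)$, the maps $f^j$ therefore converge to a quotient map $F:\Omega\to\Omega'$ by $\Gamma$. It has exactly two critical values, $0$ and $v'$. Their hyperbolic distance in $\Omega'$ is $O(\kappa)$, and $\dist(0,\partial\Omega')\le1$. Hence $0<|v'|\le C\kappa$ with an absolute constant $C$, and so $|v'|<r_0$ by the choice of $c_0$.

On $\Omega'$, the function $\mu_v$ is the push-forward of a constant line field by $F$. So it is continuous on $\Omega'\setminus\{0,v'\}$. Near $v'$ it is asymptotic to a constant multiple of $(z-v')/|z-v'|$, since $F$ has simple critical points over $v'$. Thus $\mu_v$ is continuous on a punctured neighbourhood of $0$, but has no continuous version on $D(0,r_0)\setminus\{0\}$. This contradicts \eqref{rzero} and completes the proof. \qed

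\section{Line fields and hyperbolicity}

\begin{proof}[Proof of Theorem \ref{dense}]
By Theorem \ref{EL}, every non-empty open subset of $\M_f$ contains a ball $B=\{f_\lambda\}$ over which the Julia set moves holomorphically, and in which there are no indifferent or superattracting cycles. The Fatou set of each $f_\lambda$ is then a union of attracting basins, possibly empty. After shrinking $B$, we may assume that the same $k\le q$ singular values are attracted for all $\lambda\in B$. We show that $k=q$. Let $f_0$ be the centre of $B$.

Consider an attracting cycle which attracts $l$ singular values. Let $\chi_\lambda$ be the Koenigs coordinate at one of its points, and let $w_1(\lambda),\dots,w_l(\lambda)$ be iterates of these singular values in a small linearizing disk. As the cycle is not superattracting, at least one of the singular orbits does not land on it. So we may assume that $\chi_\lambda(w_1(\lambda))\ne0$ near $0$. Impose the $l$ holomorphic conditions that the multiplier and the ratios $\chi_\lambda(w_i(\lambda))/\chi_\lambda(w_1(\lambda))$, $2\le i\le l$, keep their values at $\lambda=0$. Doing this for all attracting cycles defines an analytic set of dimension at least $q+2-k$. Moving the base point if necessary, we find a smooth ball $Y$ of at least this dimension in that set.

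Over $Y$, the maps
$$h_\lambda=\chi_\lambda^{-1}\circ\left(\frac{\chi_\lambda(w_1(\lambda))}{\chi_0(w_1(0))}\,\chi_0\right)$$
form a holomorphic motion of the linearizing disks by conformal conjugacies, and this motion follows the singular orbits. By Theorem \ref{EL}$(i)$, singular values do not collide and their preimages move holomorphically. So the motion lifts successively under $f_\lambda$ to a motion of the full basins by conformal conjugacies, exactly as in \cite{MSS,McS}. Together with the motion of the Julia set we obtain a holomorphic motion $h_\lambda$ of $\C$ which conjugates $f_0$ to $f_\lambda$.

By the $\lambda$-lemma \cite{MSS}, $h_\lambda$ is quasiconformal. Its Beltrami coefficient $\nu$ is $f_0$-invariant and vanishes on the Fatou set. If $\nu$ were non-zero on a set of positive area, then $\nu/|\nu|$ would define an invariant line field on $\J(f_0)$. By Theorem \ref{nolf}, $h_\lambda$ is therefore affine. So $Y$ lies in the affine conjugacy class of $f_0$, which has dimension at most two. Thus $k=q$, and every map in $B$ is hyperbolic.
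\end{proof}

\end{document}
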